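\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{defns}[theorem]{Definitions}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\veps}{\varepsilon}

\begin{document}

\title{The Shapes of Rotation Sets of Torus Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which planar convex bodies are rotation sets of homeomorphisms of the two-torus when they are placed in generic position. If no edge of the body ends at a corner, then a residual set of its congruent copies are rotation sets. If some edge ends at a corner, then the copies which are rotation sets form a meagre set of measure zero. In particular, every convex body with $C^1$ boundary is congruent to a rotation set, however its flat pieces are arranged. For bodies with $C^6$ boundary we give a sufficient Diophantine condition on the position, which holds almost everywhere.
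\end{abstract}

\maketitle

\section{Introduction}

When a map of a manifold is isotopic to the identity, each orbit traces out a path, and the average homology class of this path per unit time is the rotation vector of the orbit~\cite{Sch,Fried}. For a homeomorphism of $\T^2$ isotopic to the identity, with lift $F\colon\R^2\to\R^2$, Misiurewicz and Ziemian~\cite{MZ1} defined the {\em rotation set}
\[
\rho(F)=\Bigl\{\lim_{i\to\infty}\frac{F^{n_i}(p_i)-p_i}{n_i}\,:\,p_i\in\R^2,\ n_i\to\infty\Bigr\},
\]
and proved that it is compact and convex. Which compact convex sets arise? This is the first of the four questions around which Boyland, de Carvalho and Hall organize~\cite{BCH}. We study it for {\em convex bodies}, that is, compact convex sets with interior.

The examples in the literature are few. Kwapisz realized all rational polygons~\cite{Kw1}, and some bodies with infinitely many vertices~\cite{Kw2} (see also~\cite{PBC}). The family of~\cite{BCH} contains bodies with totally irrational extreme points, and bodies with an {\em exceptional interval}, a boundary segment whose irrational endpoints are limits of rational vertices. All of these sets have countably many extreme points, and whether a round disk can occur is listed as open in~\cite{JKT,PBC}. In the other direction, Le Calvez and Tal~\cite{LT} showed that the boundary of a rotation set cannot contain a segment of irrational slope with a rational point in its interior. For rotation sets without interior we refer to Liu~\cite{Liu}.

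The obstruction of Le Calvez and Tal concerns the position of a body relative to the rational points. It is therefore natural to separate shape from position, and to ask which bodies are rotation sets when their position is generic. We answer this question for all convex bodies.

\subsection*{Shapes}
An {\em edge} of a convex body is a maximal non-trivial closed segment in its boundary. A {\em corner} is a boundary point with more than one supporting line.

\begin{theorem}\label{thm:generic}
Let $K\subset\R^2$ be a convex body, and let $\cM(K)$ be the set of rigid motions $m$ of the plane for which $m(K)$ is a rotation set.
\begin{enumerate}[a)]
\item If no edge of $K$ ends at a corner, then $\cM(K)$ is residual.
\item If some edge of $K$ ends at a corner, then $\cM(K)$ is meagre and has measure zero.
\end{enumerate}
\end{theorem}

Thus {\em every convex body with $C^1$ boundary is congruent to a rotation set}. This includes the stadium, and bodies whose edges are dense in the boundary and carry all of its length. Strictly convex bodies are also covered, but the main difficulty lies in the edges. Those of a generic copy lie on lines containing no rational point, and the theorem realizes any number of them at once, with the rest of the boundary prescribed exactly.

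\subsection*{Positions}
A residual set can have measure zero. For smooth bodies we can say more. The line $\lambda_1x+\lambda_2y+\lambda_3=0$ is {\em non-singular}, in the sense of Khintchine, if there are $c>0$ and arbitrarily large $N$ such that $|\lambda\cdot n|\ge cN^{-2}$ for all $n\in\Z^3$ with $0<|n|\le N$. Almost every line is non-singular~\cite[Chapter~V]{Cas}. An example is $y=2^{1/3}x+2^{2/3}$.

\begin{theorem}\label{thm:smooth}
Let $K$ be a convex body with $C^6$ boundary. If the boundary contains no rational point, and every edge lies on a non-singular line, then $K$ is a rotation set. In particular, $\cM(K)$ has full measure for every convex body with $C^6$ boundary.
\end{theorem}

We do not decide every position of every body, and the maps which we construct are only homeomorphisms: see Section~\ref{sec:questions}.

\subsection*{Outline of the paper}
Theorems~\ref{thm:generic}a) and~\ref{thm:smooth} follow from one criterion, Theorem~\ref{thm:main}, which is stated in Section~\ref{sec:prelims}. The homeomorphism is a limit of return maps of vector fields on $\T^3$. Take a rational polygon $P\subset K$, and a closed surface dual to each of its sides. A vector field which crosses all of these surfaces positively has rotation set inside $P$, while the curves in which adjacent surfaces meet have the vertices of $P$ as their mean rotation vectors. We want the vector field to follow these curves more and more closely as $P$ tends to $K$. The difficulty is at triple points, where the curves branch. We will confine the relevant triple points to times near $0$ at even stages and near $1/2$ at odd stages. Each stage then fixes the vector field, as precisely as we like, on half of the period.

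In Section~\ref{sec:chains} we solve the problem of confining triple points to a given open set, in a linear model. In Section~\ref{sec:arr} we use this to carry out the induction. Section~\ref{sec:approx} verifies the criterion in the cases of Theorems~\ref{thm:generic}a) and~\ref{thm:smooth}, and Section~\ref{sec:corner} proves Theorem~\ref{thm:generic}b).

Several ingredients are classical. The duality between transverse surfaces and rotation vectors is due to Schwartzman~\cite{Sch} and Fried~\cite{Fried}. Corner cutting and its relation to total positivity come from geometric design~\cite{GM}. The concentration of orbits on thin roads recalls Hedlund's example~\cite{Hed} and the Denjoy constructions of~\cite{Kw2}, and the limiting procedure is in the spirit of Anosov and Katok~\cite{AK}. Section~\ref{sec:corner} uses the winding of one orbit about another. Arguments of this kind were applied to rotation segments by Koropecki, Passeggi and Sambarino~\cite{KPS} and by Liu~\cite{Liu}.

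\section{Preliminaries}\label{sec:prelims}

\subsection{Rotation theory}
We use the following results.
\begin{enumerate}[(R1)]
\item $\rho(F)$ is the set of mean displacements of invariant probability measures, and each extreme point is the mean displacement of an ergodic one~\cite{MZ1}.
\item The map $F\mapsto\rho(F)$ is continuous, for the uniform and Hausdorff topologies, wherever $\rho(F)$ has interior~\cite{MZ2}.
\item Suppose that $\rho(F)$ has interior. Then the distance from $F^n(p)-p$ to $n\rho(F)$ is bounded over $p\in\R^2$ and $n\ge1$. If the mean displacement of an invariant measure lies on a supporting line $\{\ell=h\}$, with $\ell$ linear, then $\ell(F^n(p)-p)-nh$ is uniformly bounded on the lift of its support~\cite[Theorem~D and Proposition~E]{LT}.
\end{enumerate}

\subsection{Forms and convex lists}
The last coordinate of $\R^3$ is the {\em time} $t$. We identify $v\in\R^2$ with $(v,1)$. A linear form on $\R^3$ is then an affine function on the plane, and a vector with $t>0$ determines a point of the plane. A {\em $v$-line} is a line in $\R^3$ or $\T^3$ parallel to $(v,1)$, and $\partial_v$ is the derivative along this vector. A point of the plane is {\em totally irrational} if no non-zero integer form vanishes at it. A line of the plane is {\em totally irrational} if it has irrational slope and no rational point.

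A function {\em of class $\xi$} is a smooth $U\colon\R^3\to\R$ such that $U-\xi$ is $\Z^3$-periodic. Maps $H\colon\R^3\to\R^3$ will always be smooth with $H-\id$ periodic. They are also regarded as maps of $\T^3$, and we write $|H|=\|H-\id\|_{C^1}$. A {\em slide along $v$} is a diffeomorphism $p\mapsto p+\sigma(p)v$. A {\em staircase of width $w<1/2$} is a smooth odd function $\Phi\colon\R\to\R$ with $\Phi(s+1)=\Phi(s)+1$, whose derivative is positive on the {\em riser} $(-w,w)+\Z$ and zero elsewhere.

For forms $Z,Z'$, let $Z\times Z'$ be the vector with $Z''(Z\times Z')=\det(Z,Z',Z'')$. A cyclic list of forms is {\em convex} if every cyclically ordered triple has non-negative determinant. The sides of a convex polygon, taken counterclockwise and given by forms positive on the interior, are an example. To {\em cut} a list is to perform a sequence of the following operations: multiply a member by a non-negative number; delete a member; insert a non-negative combination of two consecutive members between them.

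Cutting preserves convexity. On a linearly ordered list it acts by a matrix with non-negative minors. Hence each new member is a non-negative combination of old ones, and each new product $Z_i'\times Z_j'$ with $i<j$ is a non-negative combination of the products $Z_k\times Z_l$, $k<l$, of the old members involved. Our cuts of cyclic lists are local, so that this applies to any short stretch.

\subsection{Approximable edges}
Until Section~\ref{sec:corner}, $K$ is a convex body none of whose edges ends at a corner. Its edges are then disjoint, and collapsing them turns $\partial K$ into a circle. Let $\cN$ be the set of boundary points on no edge. Every arc of $\partial K$ which is not inside an edge contains uncountably many points of $\cN$, and a line contains at most two. Hence totally irrational points of $\cN$ accumulate on each point of $\cN$ from both sides, and on each end of each edge.

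Let $E=[v_-,v_+]$ be an edge, oriented counterclockwise, with inward unit normal $\nu$. An {\em $\veps$-extension} of $E$ is an arc $A\supset E$ of $\partial K$ with ends in $\cN$, which is a graph over an interval of the line of $E$ overshooting $v_\pm$ by distances $d_\pm<\veps$. Let $\beta(A)$ be the greatest absolute slope of this graph. It tends to zero with $\veps$.

A set of real numbers is {\em $\veps$-rich} if it contains a point of $(-\veps,0)$, and a sequence of more than $1/\veps$ points of $(0,\veps)$ each of which is less than $\veps$ times the next.

\begin{defn}[Approximable edge]\label{def:approx}
The edge $E$ is {\em approximable} if the following hold for all $\veps>0$.
\begin{enumerate}[(A)]
\item There are an $\veps$-extension $A$ and an integer form $\zeta$ with
\[
\veps d_\pm<\zeta(v_\pm)<2\veps d_\pm,\qquad \zeta(\nu,0)<0,\qquad \beta(A)|\zeta|<\veps^2.
\]
\item For every integer form $\zeta$ which is positive on $E$, there are an $\veps$-extension $A$ and an integer form $\eta$ with $\beta(A)|\eta|^2<\veps$, such that the function $q=\eta/\zeta$ satisfies $|q(v_-)|<\veps$ and $|1-q(v_+)|<\veps$, and both $q$ and $1-q$ take $A\cap\cN$ to $\veps$-rich sets.
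\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:main}
Let $K$ be a convex body with no rational boundary point and no edge ending at a corner. If every edge of $K$ is approximable, then $K$ is a rotation set.
\end{theorem}

\section{Chains over an arc of the boundary}\label{sec:chains}

\subsection{Chains}
In this section $A$ is an arc of $\partial K$ with ends $v,v'\in\cN$. We assume that, in coordinates $(x,z)$ given by a positive basis of $\Z^2$, it is the graph of a Lipschitz convex function of $x$, with $K$ above it.

A list of forms $Z_1,\dots,Z_n$ is a {\em convex path from $p_0$ to $p_n$} if each $Z_i$ has positive $z$-coefficient, the lines $Z_i=0$ have non-decreasing slopes, and there are points $p_1,\dots,p_{n-1}$ of the plane such that $x(p_0)\le\dots\le x(p_n)$ and $Z_i$ vanishes at $p_{i-1}$ and $p_i$.

\begin{defns}[Chain, holonomy, flatness]
A {\em chain} over $A$ consists of successive vertices $v=v_0,\dots,v_n=v'$ in $A\cap\cN$, with $n\ge11$ and sides $\xi_1,\dots,\xi_n$; functions $U_i$ of class $\xi_i$; and a diffeomorphism $H$, the {\em holonomy}. We require that $U_1=\xi_1$, that $U_n=\xi_n\circ H$, and that at every point $(dU_i)$ is a convex path from $v$ to $(DH)^{-1}v'$.

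The chain is {\em flat} at a point if any eleven consecutive $dU_i$ span at most a plane there. It has {\em flat ends} at the point if the first eleven vanish at $v$, and the last eleven at $(DH)^{-1}v'$.
\end{defns}

Our chains are given by formulas which depend continuously on the vertices. They keep all of their stated properties, with the same exceptional compact sets, when the vertices are moved slightly in the plane, possibly off $\partial K$. We include this stability in the definition.

Given chains over adjacent subarcs of $A$, we {\em concatenate} them by composing the functions of the second with the holonomy of the first. A slide along the common vertex may be inserted, since it preserves the forms which vanish there. The result is a chain provided that the maps involved are close enough to the identity in $C^1$, in terms of $A$ only. Indeed, the slopes and points of a convex path are bounded in terms of its first and last lines and its endpoints, and a projective map near the identity takes such a path to a convex path. Eleven consecutive differentials which straddle the joint have a common zero wherever both chains have flat ends.

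If the holonomy is the identity and $\lambda$ is the chord $vv'$, then
\begin{equation}\label{eq:cut}
(dU_1,\dots,dU_n)\text{ is obtained at each point by cutting }(\xi_1,\lambda,\xi_n),
\end{equation}
since in the dual plane it is a convex arc from $\xi_1$ to $\xi_n$ in the triangle with these three vertices.

\begin{theorem}\label{thm:chain}
Suppose that the edges in $A$ are approximable, and that an open set $G\subset\T^3$ meets every $u$-line for every $u\in A$. Then there is a chain over $A$ with identity holonomy which is flat, with flat ends, outside a compact subset of $G$.
\end{theorem}

We begin with clocks which advance only in $G$.

\begin{lemma}\label{lem:clock}
Let $G$ be an open set meeting every $u$-line, $u\in A$. There are a compact set $G_0\subset G$, a number $T$, and functions $\theta_u$ of class $t$, depending smoothly on $u$ in a neighborhood of $A$, such that $1\le\theta_u-t<T$, and $\partial_u\theta_u\ge0$ with equality off $G_0$. Every segment of duration $T$ of a $u$-line meets the interior of $G_0$.
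\end{lemma}

\begin{proof}
By compactness there are $T$ and a smooth $\varphi\ge0$ with support $G_0\subset G$ such that $D(p)=\int_0^T\varphi(p+su)\,ds>0$ for all $p$, and all $u$ near $A$. Let
\[
h(p)=\int_0^T\!\!\int_0^s\frac{\varphi(p+(s-r)u)}{D(p-ru)}\,dr\,ds .
\]
Then $1-\partial_uh(p)=\varphi(p)\int_0^TD(p-su)^{-1}ds$. Take $\theta_u=t-h+\text{constant}$, and increase $T$.
\end{proof}

\subsection{Chains away from the long edges}
We say that an edge $E$ {\em can be bridged in} an open set if that set has a compact subset $C$ with the following property: for every $\veps>0$ there is a chain over an $\veps$-extension of $E$, with $|H|<\veps$, which is flat with flat ends off $C$.

\begin{lemma}\label{lem:bulk}
Let $G\subset G^+$ be open sets. Suppose that $G$ meets every $u$-line, $u\in A$, and that every edge in $A$ can be bridged in $G^+$. Then there is a chain over $A$ with identity holonomy which is flat off a compact subset of $G^+$, and has flat ends off a compact subset of $G$.
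\end{lemma}

\begin{proof}
We build chains over short subarcs whose holonomies nearly cancel, and then remove what is left.

\medskip
\noindent\textbf{Step 1: A recursion.}

Take a short subarc and a polygonal path inscribed in it, with sides $\xi_i$ normalized to have $z$-coefficient one. Divide its range of abscissas into {\em pieces} by points $s_0<\dots<s_L$, of which only $s_0$ and $s_L$ are abscissas of vertices. Let $u_k$ be the point of the path over $s_k$, let $\lambda_k$ be the side containing it, and put $\omega_k=x-s_kt$. Suppose that we are given functions $\tau_k$ of class $t$ with $\partial_{u_k}\tau_k\ge0$, and non-decreasing $R_k\colon\R\to\R$ such that $R_k(\Omega)$ has class $\omega_k$ whenever $\Omega$ does.

Start with $U_1=\xi_1$ and $\Omega_0=\omega_0$. Writing $\Lambda_k$ for the function $U_i$ attached to the side $\lambda_k$, define $H_k$ and $\Omega_{k+1}$ by
\[
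(\lambda_k,\omega_k,t)\circ H_k=(\Lambda_k,\Omega_k,t),\qquad
\Omega_{k+1}=\Omega_k-(s_{k+1}-s_k)\,\tau_k\circ H_k .
\]
At a vertex with abscissa $(1-r)s_k+rs_{k+1}$, where the slope jumps by $\beta_i$, put
\[
U_{i+1}=U_i-\beta_i\bigl((1-r)R_k(\Omega_k)+rR_{k+1}(\Omega_{k+1})\bigr).
\]
If all of the $U_i$ and $\Omega_k$ are $C^1$-close to their classes, this is a chain with holonomy $H_L$. For the differentials $dU_i$ over the $k$th piece agree modulo $d\Omega_k$ and $d\Omega_{k+1}$, so that
\begin{equation}\label{eq:det}
\det(d\Omega_k,dU_i,-d\Omega_{k+1})=(s_{k+1}-s_k)\det DH_k\cdot(\partial_{u_k}\tau_k)\circ H_k\ge0.
\end{equation}
The line $dU_i=0$ therefore meets the nearly vertical line $d\Omega_k=0$ no further to the right than it meets $d\Omega_{k+1}=0$. It meets $dU_{i+1}=0$ at a point between these two which moves to the right with $r$. (If $R_k'=R_{k+1}'=0$ the lines coincide, and we use the left hand point.)

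At a given point, call the $k$th piece {\em frozen} if~(\ref{eq:det}) vanishes, and the index $k$ {\em active} if $R'_k(\Omega_k)\ne0$. Over a frozen piece, $d\Omega_k$, $d\Omega_{k+1}$ and all of the $dU_i$ have a common zero. Hence the $dU_i$ over a run of pieces have a common zero provided that every piece between two active indices of the run is frozen.

The choice $L=1$, $R_0=R_1=\id$, $\tau_0=\theta_{u_0}$ gives the {\em frozen chain}. It is flat with flat ends off $G_0$, and $|H_1|$ is at most a constant times the length of the subarc.

\medskip
\noindent\textbf{Step 2: Division of $A$.}

Fix $v^*\in\cN$ in the interior of $A$. We choose in turn a small $w$, a staircase $\Phi$ of width $w$, the integer $L=\lceil1/w\rceil$, a much smaller $\delta$, and a large multiple $N$ of $L$. Constants in $O(\cdot)$ depend only on $A$, $v^*$ and $G$. Constants denoted $C'$ depend on everything except $N$, and $o(1)$ refers to $N\to\infty$.

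Bridge finitely many edges, so that the others have total length less than $w$. We take the bridged arcs to be disjoint and to miss $v,v^*,v'$, and their holonomies to satisfy $\sum|H|<w$. Cover all but length $w$ of the range of $x$ by finitely many intervals $[a/b,a'/b']$ with disjoint interiors, $a'b-ab'=1$ and $b,b'>1/\delta$; they can be taken from a Farey sequence of high order. For each such interval put
\[
\zeta=(bx-at)+(a't-b'x),\qquad \eta_k=N(bx-at)-k\zeta=q_k(x-s_kt)\quad(0\le k\le N).
\]
These are integer forms, and $0<\zeta<\delta$ over the interval. The points $s_k$ divide the interval into pieces of length between $1/(C'N)$ and $C'/N$, and
\begin{equation}\label{eq:slow}
q_k|s_j-s_k|\le|j-k|\,\delta .
\end{equation}
Group the pieces into {\em blocks} of $L$. Within a block their lengths have ratios $1+o(1)$.

Discard a block if it meets a bridged arc or one of $v,v^*,v'$; if the slope of $A$ increases by more than $N^{-1/2}$ over it; or if it meets an edge longer than a third of the shortest piece. There are $O(N^{1/2})$ blocks of the second kind, and only $o(N)$ such edges. Move the ends of each remaining block into its first and last pieces, so that they lie in $\cN$. The {\em gaps} which are covered by neither blocks nor bridged arcs then have total length $O(w)$. Divide one of them at $v^*$, and give each gap a frozen chain.

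\medskip
\noindent\textbf{Step 3: The chain over a block.}

Number the division points of the block $s_0,\dots,s_L$. Choose its vertices in tiny clusters of twelve, with a cluster at each end, so that any two consecutive clusters lie over two adjacent pieces. This is possible because the block meets no long edge. Let $c_1,\dots,c_{L-1}$ be independent and uniform in $[0,1]$, and put $R_0=R_L=\id$ and
\[
R_k(s)=\bigl(\Phi(q_ks+c_k)-c_k\bigr)/q_k\qquad(0<k<L).
\]
On the first two and last two pieces put $\tau_k=\theta_{u_k}$. On the others put
\[
\tau_k=m(\theta_{u_k},\,t+a_k),\qquad
a_k=(T+1)\sum_{j\le k<j'\le j+2}\chi\bigl((j'-j)\zeta+c_j-c_{j'}\bigr).
\]
Here $m$ is a smoothed minimum: it is non-decreasing in each variable, commutes with adding a constant to both, and is the minimum when they differ by at least one. The function $\chi\colon\R/\Z\to[0,1]$ is one on $[-4w,4w]$ and zero off $[-5w,5w]$. Since $\zeta(u_k)<\delta$ we have $|\partial_{u_k}a_k|<1$, and so $\partial_{u_k}\tau_k\ge0$.

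Let $\mu\le2N^{-1/2}$ be the length of the block plus its total increase in slope. The recursion gives $|H_k|\le C'\mu$, with the same $C^1$ bound for $U_i-\xi_i$, and second derivatives are at most $C'N$. So we have a chain. By~(\ref{eq:slow}), $q_k\Omega_k=\eta_k+O(L\delta)$. If two interior indices $j<j'\le j+2$ are active at $p$, then $(j'-j)\zeta(p)+c_j-c_{j'}$ is therefore within $3w$ of an integer, so that $\tau_k=\theta_{u_k}$ near $H_k(p)$ for $j\le k<j'$. By Step~1, the chain is flat with flat ends outside an $o(1)$-neighborhood of $G_0$.

We claim that
\begin{equation}\label{eq:mean}
\|\E H_L-\id\|_{C^1}=O(w\mu).
\end{equation}
The map $H_L-\id$ is a combination of the functions $(\tau_k-t)\circ H_k$ and $R_k(\Omega_k)-\Omega_k$, with non-random vector coefficients of total size $O(\mu)$. A function of the second kind is $o(1)$, and has differential
\[
\bigl(\Phi'(\eta_k+c_k)-1\bigr)\omega_k+O(L\delta\|\Phi''\|_\infty)+o(1),
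\]
whose first term has mean zero. One of the first kind is $\tau_k-t+o(1)$ in $C^1$. The distribution of $a_k(p)$ does not depend on $p$, as we see by substituting $c_j+j\zeta(p)$ for $c_j$, and $a_k(p)=0$ with probability $1-O(w)$. Hence $\E(\tau_k-t)=\E\,m(\theta_{u_k}-t,a_k)$ is a function of $\theta_{u_k}-t$ with $C^1$ norm $O(w)$. The four end pieces contribute $O(\mu/L)$. This proves~(\ref{eq:mean}) when $\delta$ is small enough.

\medskip
\noindent\textbf{Step 4: Removal of the holonomy.}

Choose the phases independently in different blocks. Let $\Gamma_i$ be the composition of the holonomies of the first $i$ of our chains between $v$ and $v^*$. Then $|\Gamma_i|\le C'$, and the second derivatives of $\Gamma_i$ are bounded by a power of $N$. Fix $p$, and let $J_i=(\Gamma_i(p)-p,\,D\Gamma_i(p)-\id)$. The conditional mean of $J_i-J_{i-1}$ has size at most $\gamma_i(1+|J_{i-1}|)$, where $\sum\gamma_i=O(w)$ by Step~2 and~(\ref{eq:mean}). The martingale differences vanish except at blocks, where they are at most $C'\mu$, and $\sum\mu^2=O(N^{-1/2})$. By Azuma's inequality their partial sums all stay below $w$, except with probability $C'\exp(-N^{1/2}/C')$. Gronwall's inequality then gives $J_i=O(w)$.

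Applying this on a net of polynomially many points $p$, we find phases for which $|\Gamma_i|=O(w)$ for all $i$. The concatenation is then a chain from $v$ to $v^*$ with holonomy $\Gamma'$, where $|\Gamma'|=O(w)$. In the same way we obtain a chain from $v^*$ to $v'$ with holonomy $\Gamma''$. The vectors $v,v^*,v'$ are independent, so by the implicit function theorem the equation
\[
\Gamma''\bigl(\Gamma'(p+\sigma_1v)+\sigma_2v^*\bigr)+\sigma_3v'=p
\]
has a periodic solution $\sigma(p)$ with $C^1$ norm $O(w)$. Insert the corresponding slides at $v$ and $v^*$. The total holonomy is now a slide along $v'$, which can be replaced by the identity without affecting the definition of a chain.

All partial compositions move points by $O(w)$, so that the exceptional sets stay inside $G^+$ when $w$ is small. The first and last constituents are frozen chains, which gives the statement about the ends.
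\end{proof}

\subsection{Chains over an edge}
We bridge an edge first in a slab, and then in a general open set.

\begin{lemma}\label{lem:slab}
Let $E$ be approximable, let $\zeta$ be an integer form which is positive on $E$, and let $J$ be an open interval. Then $E$ can be bridged in the slab $\{\zeta\in J+\Z\}$.
\end{lemma}

\begin{proof}
After a translation the slab contains a set $C=\{\zeta\in[-\sigma,\sigma]+\Z\}$. Constants in this proof depend on $E$, $\zeta$ and $\sigma$.

\medskip
\noindent\textbf{Step 1: Curves in a two-torus.}

For the moment regard $\eta$ and $\zeta$ as coordinates on $\R^2/\Z^2$. Let $\Phi$ be a staircase of width less than $\sigma$, take an integer $n>2\max\Phi'+2$, and put $\Psi=(n\,\id-2\Phi)/(n-2)$, so that $\Psi'>0$. Define functions $\Theta_q\colon\R\to\R$ by $\Theta_0=0$, with $\partial\Theta_q/\partial q$ equal to $\Psi$ for $1/n<q<1-1/n$ and to $\Phi$ otherwise. Then $\Theta_q'$ is non-decreasing in $q$, and $\Theta_q+\Theta_{1-q}=\id$.

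For $2\le i\le n$ let $r_i=i(\eta-\Theta_{1/i}(\zeta))$, which has class $i\eta-\zeta$. We have $r_2=2\eta-\zeta$, and
\[
i\eta-r_i=i\,\Theta_{1/i}(\zeta),\qquad (i-1)r_i-i\,r_{i-1}=\Psi(\zeta).
\]
The right hand sides are integers only when $\zeta$ is. Hence any two of $\eta,r_i,r_{i-1}$ are simultaneously integers only where $\zeta\in\Z$, and the first two only at the origin. We can therefore choose staircases $\Phi_2,\dots,\Phi_n$, each much narrower than the one before, such that:
\begin{enumerate}[a)]
\item off $C$, the risers of $\Phi_n(\eta)$, $\Phi_i(r_i)$ and $\Phi_{i-1}(r_{i-1})$ are pairwise disjoint, as are those of $\Phi_n(\eta)$, $\Phi_2(r_2)$ and $\Phi_n(\eta-\zeta)$;
\item $\Phi'_{i-1}(r_{i-1})$ is bounded away from zero where the risers of $\Phi_n(\eta)$ and $\Phi_i(r_i)$ meet.
\end{enumerate}

\medskip
\noindent\textbf{Step 2: The chain.}

Take $\eta$, and an extension with slope $\beta$, from~(B), with $\veps$ very small. The form $\eta$ is bounded on $E$ and $\beta|\eta|$ is small. Hence $q=\eta/\zeta$ increases along the extension, and along any line near $E$ whose slope and height relative to $E$ are $O(\beta)$.

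Choose tiny clusters of twelve vertices in $\cN$ as follows. The outer cluster has $q\in(-\veps,0)$. It is followed by clusters numbered $i=n,n-1,\dots,2$ with $q\in(0,\veps)$, where $q$ grows by a factor greater than $1/\veps$ from each to the next. To a vertex with parameter $q$ attach the function
\[
\Omega_q=\eta-\Theta_q(\zeta)\ \text{ (outer cluster)},\qquad
\Omega_q=(1-iq)\Phi_n(\eta)+q\,\Phi_i(r_i)\ \text{ (cluster $i$)},
\]
of class $\eta-q\zeta$. At the other end of $E$ do the same with $(q,\eta,\Omega)$ replaced by $(1-q,\zeta-\eta,-\Omega)$.

The sides can be normalized so that $\xi_{k+1}=\xi_k-\beta_k(\eta-q_k\zeta)$, where $q_k$ is the parameter of the $k$th vertex, $\beta_k>0$, and $\sum\beta_k=O(\beta)$. Put $U_1=\xi_1$ and $U_{k+1}=U_k-\beta_k\Omega_{q_k}$. The lines $dU_k=0$ have slope and height $O(\beta)$ relative to $E$. Each non-zero $d\Omega_q$ is a positive multiple of $d\eta-s\,d\zeta$ for some number $s$. To see that $(dU_k)$ is a convex path, it is enough to show that $s$ is non-decreasing along the vertices at which it is defined.

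In the outer cluster $s=q\Phi'(\zeta)\le0$. In cluster $i$ we have $s=\Theta'_{1/i}(\zeta)$ off the riser of $\Phi_n(\eta)$, while on this riser
\[
s=\frac{\kappa}{1+\kappa}\,\Theta_{1/i}'(\zeta),\qquad \kappa=\frac{iq\,\Phi_i'(r_i)}{(1-iq)\Phi_n'(\eta)} .
\]
The number $\kappa$ is non-decreasing within each cluster, and from one cluster to the next by~b) and the growth of $q$. Thus $s$ is non-decreasing and at most $\Theta'_{1/2}=1/2$ at the left end of $E$. By symmetry it is non-decreasing and at least $1/2$ at the right end.

Off $C$, the non-zero $d\Omega_q$ of any two consecutive clusters are parallel. For the outer cluster and cluster $n$ this is because $\Phi'(\zeta)=0$, and for the others it follows from~a). This gives flatness.

Finally, define $H_\pm$ by $(\xi,\eta-q\zeta,\zeta)\circ H_\pm=(U,\Omega_q,\zeta)$, using the first or last side and vertex. The vectors dual to $\xi$ and $\eta-q\zeta$ in this basis have sizes $O(|\eta|)$ and $O(1)$, so that $|H_\pm|=O(\beta|\eta|^2+\veps)=O(\veps)$. The functions $U_k\circ H_-^{-1}$ form a chain with holonomy $H_+\circ H_-^{-1}$. Since $H_-$ preserves $\zeta$, it is flat with flat ends off $C$.
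\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
By Lemma~\ref{lem:bulk} it suffices to bridge each edge $E\subset A$ in $G$. Take $G_0$, $T$ and $\theta_u$ from Lemma~\ref{lem:clock}. Take $\zeta$, and an extension with slope $\beta$, from~(A), with $\veps$ very small.

\medskip
\noindent\textbf{Step 1: A path with three sides.}

Let $u_{\pm2}$ be the ends of the extension, and choose $u_{\pm1}\in\cN$ extremely close to $v_\pm$. Let $\xi_{-1},\xi_0,\xi_1$ be the sides of the path $u_{-2}u_{-1}u_1u_2$, and let $\xi_{\pm2}$ be the vertical lines through $u_{\pm2}$, positive on the inner side. For $|i|\le1$ let $p_i$ be the common zero of $\xi_{i-1}$ and $\xi_{i+1}$. It is close to $E$, and $\xi_i(p_i)<0$. By~(A), $\zeta$ is positive and $O(\veps^2)$ on the extension and at each $p_i$; at $p_0$ this uses $\zeta(\nu,0)<0$. It is comparable to $\veps d_\pm$ at $u_{\pm2}$ and $p_{\pm1}$.

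Put $a_i=3T\zeta(p_i)$. Working modulo one, the {\em $i$th zone} is $\{|\zeta-i/4|<1/8\}$, and the {\em $i$th layer} is $\{i/4\le\zeta\le i/4+a_i\}$. Define
\[
\zeta_i=\Psi_i(\zeta)+\veps'\,\Phi_i\bigl(\zeta+\zeta(p_i)(\theta_{p_i}-t)\bigr),\qquad
X_i=\xi_i+\frac{\xi_i(p_i)}{\zeta(p_i)}(\zeta_i-\zeta).
\]
Here $\veps'>0$ is chosen last. The function $\Phi_i$ is a translated staircase with riser in the middle third of $[i/4,i/4+a_i]$, so that the second term of $\zeta_i$ is locally constant off the layer. The function $\Psi_i$ is constant on this interval, has $0<\Psi_i'\le1+O(a_i)$ elsewhere, and is such that $\zeta_i=\zeta$ off the $i$th zone. Put $X_{\pm2}=\xi_{\pm2}$.

In the $i$th zone only $X_i$ is non-linear. We have $dX_i(p_i)\le0$, with equality on the part of the layer outside $G_0$. Next let $u$ be the far end of a side adjacent to $\xi_i$: that is, $u=u_{\pm2}$ if $i=0$, and $u=u_{-i}$ otherwise. Up to an error which vanishes with $\veps'$,
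\[
dX_i(u)\ge\xi_i(u)-O\bigl(|\xi_i(p_i)|\,\zeta(u)\bigr)>0,
\]
since similar triangles show that $\xi_i(u)/|\xi_i(p_i)|$ is at least a constant times $d_\pm$ in the first case, and at least a constant in the second. Moreover $\|X_{\pm1}-\xi_{\pm1}\|_{C^1}=O(\beta|\zeta|/\veps)=O(\veps)$. It follows that $(dX_{-1},dX_0,dX_1)$ is everywhere a convex path between the two vertical lines.

\medskip
\noindent\textbf{Step 2: Subdivision of the three sides.}

Define $\Pi_i$ by $\xi_j\circ\Pi_i=X_j$ for $|j-i|\le1$. It is the identity off the zones. In each zone it moves points parallel to a fixed vector, and monotonically, by the inequalities of Step~1. It therefore preserves each zone. In the $i$th zone $\zeta\circ\Pi_i=\zeta_i$. Hence there is an open slab $B_i$, of $\zeta$-width $\veps'$, whose preimage under $\Pi_i$ lies in the $i$th layer. On this preimage $D\Pi_i$ is singular off $G_0$.

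Let $G'$ be the part of the interior of $G_0$ where $3/8<\zeta<5/8$ modulo one. Since $\zeta$ is small and positive on the extension, $G'$ meets every $u$-line for $u$ in the extension. By Lemma~\ref{lem:slab} we can apply Lemma~\ref{lem:bulk} to the arc cut off by $\xi_i$, with the sets $G'\subset G'\cup B_i$. Compose the resulting functions with $\Pi_i$, and list them for $i=-1,0,1$. By~(\ref{eq:cut}) their differentials are cut from $(dX_{-2},\dots,dX_2)$, and form a convex path with the same endpoints as the path of Step~1.

Let $p\notin G_0$. Then $\Pi_i(p)\notin G'$, so that the eleven differentials on either side of a joint lie in the span of the two $dX_j$ which meet there, and similarly at the two ends. Eleven consecutive differentials from the $i$th list span at most a plane: by flatness if $\Pi_i(p)\notin B_i$, and because $D\Pi_i$ is singular otherwise.

Define $H_\pm$ by $(\xi_{\pm1},\xi_{\pm2},t)\circ H_\pm=(X_{\pm1},\xi_{\pm2},t)$, so that $|H_\pm|=O(\veps)$. Composing our functions with $H_-^{-1}$ gives a chain with holonomy $H_+\circ H_-^{-1}$ which is flat, with flat ends, off $H_-(G_0)$. This set lies in a fixed compact subset of $G$.
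\end{proof}

\section{Arrangements of surfaces in the three-torus}\label{sec:arr}

Throughout this section $K$ satisfies the hypotheses of Theorem~\ref{thm:main}.

\subsection{Arrangements}
Let $Q$ be a polygon with vertices in $\cN$ and sides $\kappa_i$. We assume that it has at least $100$ sides, and that any six consecutive sides turn through less than $\pi$. Let $P$ be a polygon with sides $\xi_i$ whose vertices are interior to $Q$, and very close to those of $Q$. After normalization,
\[
\kappa_i=l_i\xi_{i-1}+m_i\xi_i+r_i\xi_{i+1},
\]
with $m_i$ near one and $l_i,r_i$ small. Evaluation at the vertices of $P$ shows that $l_i,r_i>0$. Such a cyclic matrix is a product of two positive bidiagonal ones, since $c_i=m_i-l_ir_{i-1}/c_{i-1}$ has a solution near one. Hence $(\kappa_i)$ is cut from $(\xi_i)$ with these coefficients.

Fix $i$, and call $i-2,\dots,i+2$ the {\em window} of $i$. For $k$ in the window, let $e_k$ be the vector on which $\kappa_{i-1},\kappa_i,\kappa_{i+1}$ take the values of their coefficients of $\xi_k$. The sign patterns of these five vectors are $(+,0,0)$, $(+,+,0)$, $(+,+,+)$, $(0,+,+)$ and $(0,0,+)$. When $P$ is close enough to $Q$, expansion of the determinants shows the following.
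\begin{enumerate}[(P1)]
\item Any three of the $e_k$, in order, form a positive basis. Also $t(e_k)\neq0$, since each $e_k$ is projectively close to the intersection point of two of the three sides.
\item If $k<l$, then $\det(e_k,e_l,v)>0$ for every $v$ in the open arc of $\partial K$ cut off by $\kappa_i$, where the three forms have signs $(+,-,+)$. If $k,l\in\{i-1,i,i+1\}$, this also holds at the ends of the arc.
\end{enumerate}
We then say that $P$ is {\em snug} in $Q$. This is stable under small movements of the vertices of $Q$.

A {\em cone field} $\cO$ is an open subset of $\T^3\times\{t>0\}$ whose fibers are convex cones. Let $V$ be a smooth vector field in $\cO$ with time component one.

\begin{defn}[Arrangement]
An {\em arrangement} for $(V,\cO)$ consists of a polygon $Q$ as above with totally irrational vertices; a rational polygon $P$ which is snug in $Q$, with integer side forms $\xi_k$; and functions $W_k$ of class $\xi_k$. The surfaces $S_k=\{W_k\in\Z\}\subset\T^3$ must satisfy:
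\begin{enumerate}[(S1)]
\item at each point, the differentials $dW_k$ of the surfaces through it are independent, and form a positive basis in cyclic order if there are three;
\item $dW_k(V)>0$ on $S_k$;
\item $dW_k\times dW_l\in\cO$ on $S_k\cap S_l$ whenever $0<l-k\le5$.
\end{enumerate}
\end{defn}

The next lemma supplies the open sets to which Theorem~\ref{thm:chain} will be applied. It is here that we use the absence of rational boundary points.

\begin{lemma}\label{lem:rooms}
Suppose that $(V,\cO)$ has an arrangement, and let $I\subset\R/\Z$ be an open interval of times. There are a polygon $R$, obtained by adding vertices from $\cN$ to $Q$, with sides $\lambda_j$ cutting off arcs $A_j$ of $\partial K$; and functions $Y_j$ of class $\lambda_j$, such that:
\begin{enumerate}[a)]
\item $(dY_j)$ is everywhere convex, and each $dY_j$ is either zero or positive on $V$;
\item $dY_j\times dY_{j'}\in\cO\cup\{0\}$ whenever $0<j'-j\le3$;
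\item if $\Pi_j$ is defined by $\lambda_{j'}\circ\Pi_j=Y_{j'}$ for $|j'-j|\le1$, then the open set
\[
G_j=\T^3-\Pi_j(\{t\notin I\})
\]
meets every $v$-line for every $v\in A_j$.
\end{enumerate}
The $Y_j$ vary continuously, keeping properties a) and b), when the vertices of $R$ are moved slightly in the plane.
\end{lemma}

\begin{proof}
Choose $[t_0,t_1]\subset I$ containing the time of no triple point. Let $\Phi$ be a staircase and put $y_k=\Phi(W_k)$. The {\em $k$th wall} is the set where $W_k$ is in the closed riser. We take $\Phi$ so narrow that (S1)--(S3) hold for the walls, and that no three walls meet at a time in $[t_0,t_1]$. The list $(dy_k)$ is then convex.

Form $R$ by adding two vertices to each arc cut off by $Q$, close to its ends. The sides of $R$ are cut from those of $Q$, and hence from those of $P$. Write $\lambda_j=\sum a_{jk}\xi_k$ for the result. The functions $Y_j^0=\sum a_{jk}y_k$ satisfy a) and~b). If $A_j$ lies over the $i$th side of $Q$, then the corresponding map is
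\[
\Pi^0_j=\sum_{|k-i|\le2}y_ke_k .
\]
It has rank at most two for $t\in[t_0,t_1]$. We will perturb it to have rank three on part of this set.

\medskip
\noindent\textbf{Step 1: Faces.}

For $k<l$ in the window, the intersection of the two walls is a union of solid tori. These are fibered by circles on which $W_k$ and $W_l$ are constant, and along which time increases. Such a circle has a non-zero homology class annihilated by $\xi_k$ and $\xi_l$, so it crosses every other wall. Each section $t=t_0$ of an open solid torus has coordinates $(y_k,y_l)$, and is taken by $\Pi_j^0$ to an open parallelogram with sides $e_k,e_l$, which we call a {\em face}. The set $\Sigma=\Pi_j^0(\{t=t_0\})\subset\R^3$ is a locally finite union of faces, segments parallel to the $e_k$, and points. By degree theory it meets every line on which $t$ is not constant.

Call the pair $(k,l)$, and its faces, {\em good for $j$} if $\det(e_k,e_l,v)>0$ on the closed arc $A_j$. We claim that there is $c>0$ such that the closure in $\T^3$ of any $v$-line, $v\in A_j$, contains a segment in a good face along which both coordinates vary by at least $c$. Since $v$ is irrational, this closure contains a plane through the line.

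Suppose first that $A_j$ is a middle arc, so that all pairs are good. By (P2), a plane parallel to $v$ is parallel to at most one $e_k$. Foliate it by lines parallel to this $e_k$, or to $v$ if there is none. All of these lines meet $\Sigma$. Only countably many meet its segments, its points, or faces with a side parallel to the plane. So the plane meets a face with neither side parallel to it. This is an open condition on the plane, and compactness gives $c$.

For the end arcs, fix one face for each of the three pairs in $\{i-1,i,i+1\}$. The vertices of $Q$ are totally irrational. If the new vertices are close enough to them, every $v$-line with $v\in A_j$ therefore meets the middle half of each of these faces. By (P2), the plane cannot be nearly parallel to two of $e_{i-1},e_i,e_{i+1}$. So one of the three faces will do, and the claim is proved.

\medskip
\noindent\textbf{Step 2: The perturbation.}

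Let $\gamma=(j,k,l)$ range over the triples with $(k,l)$ good for $j$. Choose bump functions $b_\gamma$ on $\R/\Z$, each equal to one on an interval, with disjoint supports which miss $0$. Choose even integers $M_k$ which are large and of very different sizes, and put $\chi_\gamma=b_\gamma(M_ky_k)\,b_\gamma(M_ly_l)$. This function is supported inside the two walls. The supports of the $\chi_\gamma$ are disjoint, since two pairs of walls through one point have a wall in common. Each segment provided by Step~1 contains a point where the corresponding $\chi_\gamma$ is one. Since good faces are transverse to $v$, every $v$-line with $v\in A_j$ meets some good face at a point where $\chi_{(j,k,l)}>1/2$.

On each solid torus of the pair $(k,l)$ take a smooth function $\psi_\gamma$ as follows. On each passage through $t_0<t<t_1$ it is a function of $t$ with negative derivative. On one passage through a third wall $m$ of the window it is an affine function of $y_m$, which restores its value. Elsewhere it is locally constant. For small $\veps>0$ put
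\[
Y_n=Y_n^0+\veps\sum_{\gamma=(j,k,l)}\min\Bigl(\frac{a_{nk}}{a_{jk}},\frac{a_{nl}}{a_{jl}}\Bigr)\chi_\gamma\psi_\gamma .
\]
Goodness implies that the minors of $(a_{nk},a_{nl})$ in rows $j-1,j$ and in rows $j,j+1$ are positive, so that the denominators are positive. The ratio $a_{nl}/a_{nk}$ is non-decreasing in $n$. On the support of $\chi_\gamma$, the effect is therefore to add a small multiple of $\chi_\gamma\psi_\gamma$ to $y_l$ in the formulas for $n\le j$, and to $y_k$ in the formulas for $n\ge j$.

\medskip
\noindent\textbf{Step 3: Properties a) and b).}

At a point of the support of $\chi_\gamma$, take as a basis $dy_k$, $dy_l$ and the third non-zero $dy_m$, or $dt$ if there is none. Break the cyclic order at a place where the $dY^0_n$ vanish. Because the minors of $(a_{nk})$ are non-negative, the non-zero $dY_n^0$ form a convex arc in the projective triangle spanned by the basis. It is a graph with bounded slope over the side joining the first and last basis elements. The halves $n\le j$ and $n\ge j$ are moved by linear maps within $O(\veps)$ of the identity in this basis, so each remains a convex graph.

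For convexity it remains to check that $\det(dY_{j-1},dY_j,dY_{j+1})\ge0$. If there is a third wall and it belongs to the window, this determinant is positive by (P1). Otherwise it is zero, except when $t_0<t<t_1$. There it is a positive multiple of $-\veps\chi_\gamma\,\partial\psi_\gamma/\partial t$, because the minimum is concave, and is not linear on these three rows.

Positivity on $V$ persists under the small changes of $dy_k$ and $dy_l$, which are bounded away from zero on the support. So does b) for two members of the same half. A member involving neither $y_k$ nor $y_l$ can be counted in both halves. For the remaining pairs, the coefficient of $dy_k\times dy_l$ in the product is positive, so that the product is bounded away from zero and stays in $\cO$. These arguments apply uniformly to polygons near $R$.

\medskip
\noindent\textbf{Step 4: Property c).}

The map $\Pi_j$ has degree one and non-negative Jacobian, so that each regular value has exactly one preimage. On the support of $\chi_\gamma$, $\gamma=(j,k,l)$, we have $\Pi_j=\Pi_j^0+\veps\chi_\gamma\psi_\gamma e$, where $e$ is a vector transverse to the faces of $(k,l)$. The image of $\{t_0<t<t_1,\ \chi_\gamma>0\}$ therefore includes the open region between two nearby graphs over each such face. By Step~2, every $v$-line with $v\in A_j$ has an open segment in one of these regions.

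At a critical point at most two of the $dy_k$ in the window are non-zero. The perturbations belonging to indices other than $j$ only change the coefficient of some $e_k$ for which $dy_k\neq0$. Hence the critical values lie in finitely many parallelograms parallel to pairs of the $e_k$, and finitely many graphs which are $C^1$-close to good faces. If $v$ is not a vertex of $Q$, all of these are transverse to $v$. Our segment then contains a regular value, which belongs to $G_j$. If $v$ is a vertex of $Q$, then the line is dense, and meets the non-empty open set $G_j$.
\end{proof}

\subsection{The inductive step}

\begin{theorem}\label{thm:step}
Suppose that $(V,\cO)$ has an arrangement, and let $I$ be an open interval of times. Then it has an arrangement, with polygon $P$ as close to $K$ as we like, in which three surfaces taken from eleven consecutive ones meet only at times in $I$.
\end{theorem}

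\begin{proof}
Apply Lemma~\ref{lem:rooms}. Each $A_j$ turns through less than $\pi$, so is a graph in suitable integer coordinates. Theorem~\ref{thm:chain} gives a chain $(U_i)$ over $A_j$ with identity holonomy, which is flat with flat ends off a compact subset of $G_j$. By first subdividing the arcs, we can make the polygon $Q^*$ formed by all of the vertices as close to $K$ as we like. Move its vertices slightly inwards to rational points, obtaining a polygon $P'$ which is snug in $Q^*$. We use the functions $Y_j$ and the chains which belong to these moved vertices. Obtain $Q'$ from $Q^*$ by moving its vertices a much smaller distance to totally irrational points of $\cN$.

Consider the cyclic list of functions $U_i\circ\Pi_j$. By~(\ref{eq:cut}), its differentials are cut at each point from $(dY_j)$. They are therefore convex, and each is zero or positive on $V$. Two of them at distance at most five involve only four consecutive $Y_j$, so that their product lies in $\cO\cup\{0\}$.

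At a time outside $I$, the image under each $\Pi_j$ avoids the exceptional set of its chain. Any eleven consecutive differentials then span at most a plane: within a chain this is flatness, and across a joint they lie in the span of $dY_j$ and $dY_{j+1}$.

Rescale the functions to have integer classes. By Sard's theorem we can subtract constants so that, for any four or fewer of them, the origin is a regular value of the map which they define to a torus. The resulting functions $W_k'$, with $P'$ and $Q'$, form the required arrangement.
\end{proof}

\subsection{The homeomorphism}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with a sufficiently fine polygon $Q$, a snug rational polygon $P$, the constant vector field $V_0$ given by an interior point of $P$, and $\cO_0=\{t>0\}$. The functions $\xi_k-c_k$, for generic constants $c_k$, give an arrangement.

Let $I_n=(-\frac18,\frac18)+\frac n2$ and $J_n=[\frac14,\frac34]+\frac n2$, modulo one. Given an arrangement for $(V_{n-1},\cO_{n-1})$, apply Theorem~\ref{thm:step} with the interval $I_n$, taking the polygon $P_n$ within $1/n$ of $K$. Away from $I_n$ the curves $S_k\cap S_l$, $0<l-k\le5$, are pairwise disjoint. Such a curve meets there only surfaces whose index is not between $k$ and $l$, and it crosses them positively by (S1).

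Near each of these curves, interpolate between $V_{n-1}$ and the normalization of $dW_k\times dW_l$. This gives a smooth vector field $\widehat V_n$ in $\cO_{n-1}$, with time component one, which is tangent to the curves at all times in $J_n$, and satisfies $dW_k(\widehat V_n)\ge0$ on each $S_k$.

Define $\cO_n\subset\cO_{n-1}$ by removing, at times in $J_n$, all directions at distance at least $\veps_n$ from $\widehat V_n$. By Gronwall's inequality we can choose $\veps_n$ so small that a curve tangent to $\cO_n$ stays, throughout $J_n$, within $2^{-n}$ of the $\widehat V_n$-orbit of any one of its points. Let $V_n$ be a strict convex combination of $\widehat V_n$ and $V_{n-1}$ which lies in $\cO_n$. Our surfaces form an arrangement for $(V_n,\cO_n)$, and the induction continues.

For all $m\ge n$ the field $V_m$ lies in $\cO_n$. Hence the lifted transition maps of the $V_m$ over $[\frac14,\frac34]$ and over $[\frac34,\frac54]$, together with their inverses, form uniformly Cauchy sequences. The return maps $F_m$ from time $\frac14$ to time $\frac54$ therefore converge to a lift $F$ of a torus homeomorphism which commutes with integer translations.

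By (S2), the integer part of each $W_k$ of the $m$th arrangement is non-decreasing along the orbits of $V_m$. Thus $\rho(F_m)\subset P_m\subset K$.

On the other hand, the closed curves which make up $S_k\cap S_{k+1}$ have total homology class $\xi_k\times\xi_{k+1}$, a positive multiple of a vertex of $P_m$. They are tangent to $\cO_m\subset\cO_{m-1}$, so that their points at time $\frac14$ form periodic pseudo-orbits of the limit homeomorphism, with errors tending to zero as $m\to\infty$. Every extreme point of $K$ is a limit of such vertices. A weak limit of the uniform measures on the corresponding pseudo-orbits is invariant, and has this extreme point as its mean displacement. By (R1), $\rho(F)\supset K$. In particular $\rho(F)$ has interior, and (R2) gives $\rho(F)=\lim\rho(F_m)\subset K$.
\end{proof}

\section{Approximability of edges in typical position}\label{sec:approx}

The motions $m$ for which $\partial m(K)$ contains a given rational point form a closed set of measure zero. The first hypothesis of Theorem~\ref{thm:main} therefore holds on a residual set of full measure, and it remains to treat the countably many edges.

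\begin{proof}[Proof of Theorem~\ref{thm:generic}a)]
Fix an edge $E$ and $\veps>0$, and in case~(B) an integer form $\zeta$. Conditions (A) and (B) are open in the motion. It suffices to show that they are dense, in case~(B) among the motions for which $\zeta$ is positive on the edge.

Let $\lambda$ be a form which vanishes on $E$ and is negative inside $K$. For large $N$, let $\xi$ be a nearest integer form to $N\lambda$. It is bounded on $E$, and $\xi(\nu,0)$ is negative and comparable to $N$. A normal translation and a rotation, both of size $O(1/N)$, can therefore give $\xi$, or $\xi-\zeta$, any prescribed bounded values at two given boundary points sufficiently near $v_-$ and $v_+$. Having chosen $\xi$, choose an extension $A$ so short that $\beta(A)|\xi|^2$ is extremely small.

For (A), move $K$ so that $\xi(v_\pm)=\frac32\veps d_\pm$, and use the form $\xi$. For (B), choose $a_\pm\in\cN$ inside $A$ and near $v_\pm$. Move $K$ so that $\xi(a_-)=0$ and $(\xi-\zeta)(a_+)=0$, and put $\eta=\xi$. Then $q$ is strictly increasing along $A$ with bounded derivative, $q(a_-)=0$, and $q(a_+)=1$. Since $\cN$ accumulates on $a_\pm$ from both sides, (B) holds.
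\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $E$ be an edge, and let $N\to\infty$ through the values given by the non-singularity of its line. By the transference theorem between homogeneous and inhomogeneous approximation~\cite[Chapter~V]{Cas}, every form differs from some integer form by a form which has norm $O(N^2)$ and is $O(1/N)$ on $E$.

Near $E$, write $\partial K$ as the graph of a $C^6$ function $g$ over the line of $E$. The open set $\{g''>0\}$ lies under $\cN$, and accumulates on both ends of $E$. Put $l=M/N$, where $M$ is a large constant depending on $\veps$ and, in case~(B), on $\zeta$. On each side of $E$ take the nearest open interval of length $l$ on which $g''>0$, and let $A$ end over the midpoints of these intervals. Then $d_\pm\ge l/2$, and $d_\pm\to0$ as $N\to\infty$. Every point under $A$ is within $5l$ of four distinct zeros of $g''$. By Rolle's theorem $g''=O(l^4)$ there, and so $\beta(A)=o(N^{-4})$.

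For (A), choose an integer form $\zeta$ with $\zeta(v_\pm)=\frac32\veps d_\pm+O(1/N)$, and with $\zeta(\nu,0)$ negative and of order $N^2$. For (B), choose $\eta$ of norm $O(N^2)$ such that $\eta$ and $\eta-\zeta$ are $O(1/N)$ at distance $l/4$ inside the left and right ends of $A$ respectively. If $M$ is large, then $q$ passes through $0$ and $1$ at interior points of $A$ where $g''>0$, which gives richness. In both cases $\beta(A)$ times the square of the norm of the form tends to zero. So $E$ is approximable.

The last statement of the theorem follows since almost every line is non-singular.
\end{proof}

\section{Edges which end at corners}\label{sec:corner}

The motions which take a given line to one which is not totally irrational form a countable union of hypersurfaces. Theorem~\ref{thm:generic}b) is therefore a consequence of the following result.

\begin{theorem}\label{thm:corner}
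Suppose that $\rho(F)$ has interior, and has an edge on a totally irrational line. Then neither end of this edge is a corner.
\end{theorem}

\begin{proof}
Let the edge be $[v_-,v_+]\subset\{\ell=h\}$, where $\ell$ is linear and $\ell\le h$ on $\rho(F)$. We think of $\ell$ as height, and of the edge as horizontal. Suppose for a contradiction that $v_-$ is a corner. Let $F^t$, $t\in\R$, be given by a lifted isotopy from the identity to $F$.

\medskip
\noindent\textbf{Step 1: Levels.}

The open set $\{p:\ell(F^n(p))-nh>s\text{ for some }n\ge0\}$ contains the half-plane $\{\ell>s\}$. Let $O_s$ be the component containing this half-plane, together with the bounded components of its complement. The sets $O_s$ are open and simply connected, and decrease with $s$. They satisfy $F^{-1}(O_{s+h})\subset O_s$, and $O_s+m=O_{s+\ell(m)}$ for $m\in\Z^2$.

Let $u(p)=\sup\{s:p\in O_s\}$. This function is lower semicontinuous, $u\circ F\le u+h$, and $u-\ell$ is periodic, and bounded by (R3).

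Call $p$ {\em regular} if $u(F^n(p))=u(p)+nh$ for all $n\in\Z$, and if in each direction of time there are $|n_i|\to\infty$ and $m_i\in\Z^2$ such that $F^{n_i}(p)-m_i\to p$ and $u(F^{n_i}(p)-m_i)\to u(p)$. Let $\mu_\pm$ be ergodic measures with mean displacements $v_\pm$. The non-positive function $u\circ F-u-h$ has $\mu_+$-integral zero. With Poincar\'e recurrence, this shows that $\mu_+$-almost every point is regular. Each level set of $u$ is null for the lift of $\mu_+$, since otherwise recurrence would give $nh=\ell(m)$ with $n\ne0$.

By (R3), applied to two supporting lines at $v_-$, the deviation $F^n(p)-p-nv_-$ is bounded on the lift $M$ of a minimal subset of the support of $\mu_-$. The Gottschalk--Hedlund theorem~\cite{GH} gives a continuous $\phi\colon M\to\R^2$ with $\phi-\id$ periodic and $\phi\circ F=\phi+v_-$. The sublevel sets of $u-\ell\circ\phi$ are closed, periodic and forward invariant, so this function is constant. Thus $u$ is continuous on $M$, and every point of $M$ is regular. Since $v_-$ is irrational, $\phi(M)$ contains a line of rational slope, and so $u(M)=\R$.

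Only countably many numbers are local extreme values of $u|_M$. We can therefore choose a regular point $y$, with rotation vector $v_+$ in both directions of time, and $x\in M$ with $u(x)=u(y)$, such that $u|_M$ takes both larger and smaller values arbitrarily near $x$.

\medskip
\noindent\textbf{Step 2: The higher orbit passes above the lower.}

Let $p,p'$ be regular points, one of which is $y$ and the other in $M$. The direction of $F^t(p)-F^t(p')$ has opposite horizontal limits as $t\to\pm\infty$. We claim that if $u(p)>u(p')$, then its total rotation is the half turn through the upward direction.

Fix $u(p')<c<c'<u(p)$. A {\em ray} is a path with bounded horizontal extent along which $\ell\to\infty$. Take a ray from $p$ in $O_{c'}$. At the return times of $p$ we have $\ell(m_i)-n_ih\to0$. Translates of this ray therefore give rays from $F^{n_i}(p)$ in $O_{c+n_ih}$, of uniformly bounded horizontal extent. Choose such times $a\ll0\ll b$, with rays $\gamma_a$ and $\gamma_b$. Then $\gamma_a$ lies strictly to one side of the vertical line through $F^a(p')$, and $\gamma_b$ lies strictly to the other side of the vertical line through $F^b(p')$.

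Carry $\gamma_b$ back by the isotopy to time $a$. We obtain a ray $\gamma$ in $O_{c+ah}$. This set does not contain $F^a(p')$, so the moving ray never meets $F^t(p')$. Its distant points remain almost vertically above $F^t(p')$. The rotation between times $a$ and $b$ is therefore the angle swept out by $\gamma$ as seen from $F^a(p')$, minus the angle swept out by $\gamma_b$ as seen from $F^b(p')$. Since $O_{c+ah}$ is simply connected, we may replace $\gamma$ by $\gamma_a$. Each of the two angles is then nearly a quarter turn from the horizontal to the upward direction, which proves the claim.

\medskip
\noindent\textbf{Step 3: The contradiction.}

We have $y\notin M$. For $x'\in M$, the direction of $F^t(y)-F^t(x')$ converges as $t\to\pm\infty$, locally uniformly in $x'$. Its total rotation is therefore a locally constant function of $x'$. By Steps 1 and~2, it takes both of the values $\pi$ and $-\pi$ in every neighborhood of $x$.
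\end{proof}

\section{Questions raised by the construction}\label{sec:questions}

\begin{enumerate}[a)]
\item The regularity in Theorem~\ref{thm:smooth} is not expected to be optimal. How flat must the boundary be at the ends of an edge for $\cM(K)$ to have full measure? Is almost every stadium a rotation set?
\item Theorem~\ref{thm:corner} gives a necessary condition on a totally irrational edge, and Definition~\ref{def:approx} gives a sufficient one. Is there an arithmetic condition which is both?
\item Theorem~\ref{thm:main} excludes rational boundary points. What should replace it for an arbitrary convex body which has them?
\end{enumerate}

The numbers $\veps_n$ in the proof of Theorem~\ref{thm:main} control the vector fields only in the $C^0$ topology. Which of the bodies with edges in Theorem~\ref{thm:smooth} are rotation sets of diffeomorphisms?

\end{document}
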